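\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{cor}[thm]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{\sc Example}
\newtheorem{de}[thm]{\sc Definition}
\newtheorem{rem}[thm]{\sc Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ob}{\overline{\Omega}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Fefferman's measure and CR Yamabe invariants]{The Isoperimetric Problem for Fefferman's Measure and CR Yamabe Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\C^N$, $N\geq2$, be a bounded strictly pseudoconvex domain. We prove a Bochner formula for the boundary values of holomorphic $N$-forms. It has no torsion term, and its remainder is a nonnegative form extending the CR Paneitz form. We deduce a sharp lower bound for the isoperimetric quotient of Fefferman's hypersurface measure in terms of the CR Yamabe constant of $\partial\Omega$. Thus the ball has the least quotient among its biholomorphic images, and we show that it realizes the minimax conjectured by Donaldson and Lehmann. We also prove the analogue of Alexandrov's theorem: the only critical points of the quotient are the images of balls under biholomorphisms with constant Jacobian.
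\end{abstract}

\maketitle

\section{Introduction, Statements and Notation}
A strictly pseudoconvex hypersurface in $\C^N$ carries a measure, found by Fefferman \cite{F}, which is preserved by all biholomorphisms of Jacobian one. It is the complex counterpart of affine surface area. Its isoperimetric problem was studied in $\C^2$ by Hammond \cite{H} and by Barrett and Hammond \cite{BH}, and in all dimensions by Donaldson and Lehmann \cite{DL}. The sphere turns out to be a saddle point. The second variation is nonnegative along deformations induced by holomorphic maps, and negative in most other directions.

This leaves two global questions. The first is the conjecture of \cite{DL} that the sphere solves a minimax problem. We take this to mean that one minimizes over the biholomorphic images of a domain and then maximizes over all domains. The second is whether there are critical points other than the obvious ones. To our knowledge this was known only under extra hypotheses, such as CR equivalence with the sphere (see \cite{Li} and \cite{H}). In this paper we treat both questions.

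We follow the conventions of \cite{L}. Let $N=n+1\geq2$ and let $\B$ be the unit ball of $\C^N$. Throughout, $\Omega\subset\C^N$ is a bounded strictly pseudoconvex domain with smooth boundary $M$, which is necessarily connected, and $\rho$ is a defining function that is strictly plurisubharmonic on $\Ob$. A contact form $\theta$ is a positive multiple of $-i\partial\rho|_M$. We denote its characteristic vector field by $T$, and use frames $\{T,Z_\alpha,Z_{\bar\alpha}\}$ whose dual coframes satisfy
\[
d\theta=i\theta^\alpha\wedge\theta^{\bar\alpha},\qquad
d\theta^\alpha=\theta^\beta\wedge\theta_\beta{}^\alpha+\theta\wedge\tau^\alpha,\qquad
\tau^\alpha=A^\alpha{}_{\bar\beta}\theta^{\bar\beta}.
\]
Repeated Greek indices are summed from $1$ to $n$. Here $A$ is the pseudohermitian torsion. The Ricci tensor is given by $d\theta_\gamma{}^\gamma\equiv R_{\alpha\bar\beta}\theta^\alpha\wedge\theta^{\bar\beta}$ mod $\theta$, and its trace $R$ is the Webster curvature. Subscripts on functions and sections denote covariant derivatives, the index $0$ standing for $T$. We put
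\[
\sigma=\theta^1\wedge\dots\wedge\theta^n,\qquad dV_\theta=\frac{1}{n!}\,\theta\wedge(d\theta)^n=i^{n^2}\theta\wedge\sigma\wedge\bar\sigma .
\]
The CR Yamabe constant is
\[
Y(M)=\inf_\theta\ \Big(\int_M dV_\theta\Big)^{-n/N}\int_M R\,dV_\theta .
\]

For $N$-forms $\eta,\eta'$ on $\Omega$ we use the Hermitian pairing
\[
(\eta,\eta')=i^{N^2}\int_\Omega\eta\wedge\overline{\eta'}.
\]
Let $\cA$ be the space of holomorphic $N$-forms that are smooth on $\Ob$. For $\Psi\in\cA$ we write $\|\Psi\|^2=(\Psi,\Psi)$. The pull-back of $\Psi$ to $M$ has the form $a\,\theta\wedge\sigma$, and we set $|\Psi|_\theta=|a|$. If $\hat\theta=e^u\theta$, then
\begin{equation}\label{scale}
dV_{\hat\theta}=e^{Nu}dV_\theta,\qquad |\Psi|^2_{\hat\theta}=e^{-(N+1)u}|\Psi|^2_\theta .
\end{equation}
Hence $|\Psi|_\theta^{p}\,dV_\theta$ does not depend on $\theta$ for the exponent $p=2N/(N+1)$, which we now fix. Let $dz=dz_1\wedge\dots\wedge dz_N$.

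\begin{de}
The Fefferman area, the volume and the isoperimetric quotient of $\Omega$ are
\[
F(\Omega)=\int_M|dz|_\theta^{p}\,dV_\theta,\qquad V(\Omega)=\|dz\|^2,\qquad Q(\Omega)=\frac{F(\Omega)^{(N+1)/N}}{V(\Omega)}.
\]
The Fefferman contact form is the one for which $|dz|_\theta\equiv1$. We call $\Omega$ a \emph{unimodular ball} if it is the image of $\B$ under a biholomorphism with constant Jacobian.
\end{de}

The quotient $Q$ is unchanged by biholomorphisms with constant Jacobian. Our first result compares it with a CR invariant.

\begin{thm}\label{main1}
For every $\Omega$ we have $n\,Q(\Omega)\geq Y(M)$. Equality holds if and only if $\Omega$ is a unimodular ball.
\end{thm}

Let $Q_*(\Omega)$ be the infimum of $Q(G(\Omega))$ over all smooth embeddings $G:\Ob\to\C^N$ that are holomorphic in $\Omega$. The next theorem answers the first question.

\begin{thm}\label{main2}
We have
\[
\sup_\Omega Q_*(\Omega)=Q_*(\B)=Q(\B).
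\]
If $N\geq3$ and $Q_*(\Omega)=Q(\B)$, then $M$ is locally spherical. If moreover $M$ is simply connected, then $\Omega$ is biholomorphic to $\B$.
\end{thm}

\begin{rem}
The minimax value is thus determined in all dimensions. We do not decide whether a domain inequivalent to $\B$ can attain the same value when $N=2$, or when $M$ is spherical and not simply connected.
\end{rem}

A domain is a critical point of $Q$ exactly when its Fefferman contact form has constant Webster curvature (see \cite{H,DL}). The second question is answered without any hypothesis on the shape or the topology of $\Omega$.

\begin{thm}\label{main3}
The Fefferman contact form of $\Omega$ has constant Webster curvature if and only if $\Omega$ is a unimodular ball.
\end{thm}

These theorems rest on the following inequality of Heintze--Karcher type. The contact form in it is arbitrary, and no bound on its torsion is needed.

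\begin{thm}\label{main4}
If $\theta$ is a contact form with $R>0$, then for all $\Psi\in\cA$,
\begin{equation}\label{HK}
\|\Psi\|^2\leq n\int_M\frac{|\Psi|_\theta^2}{R}\,dV_\theta .
\end{equation}
If equality holds for some $\Psi\neq0$, then there is a biholomorphism $w:\Omega\to\B$ such that $\Psi$ is a constant multiple of $dw_1\wedge\dots\wedge dw_N$.
\end{thm}

On the ball we obtain Carleman's inequality \cite{Ca} in several variables.

\begin{cor}\label{carl}
Let $dv$ and $d\mu$ be the volume measure of $\B$ and the surface measure of $\partial\B$, both normalized to have mass one. For $f$ in the Hardy space $H^p(\B)$, $p=2N/(N+1)$,
\[
\Big(\int_{\B}|f|^2dv\Big)^{1/2}\leq\Big(\int_{\partial\B}|f|^p\,d\mu\Big)^{1/p}.
\]
\end{cor}

In the disc, all contractive inclusions of this kind were proved by Kulikov \cite{Ku}. In the ball, Burbea \cite{Bu} treated the case where the ratio of the exponents is an integer, which excludes our ratio $(N+1)/N$. The extension of Kulikov's method by Li and Su \cite{LS} assumes the isoperimetric conjecture for complex hyperbolic space.

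We now describe the method. It comes from Chanillo, Chiu and Yang \cite{CCY}. On a CR $3$-manifold they arranged the Bochner formula of the Kohn Laplacian so that all the torsion is absorbed by the Paneitz operator $P_0$. If $P_0\geq0$, the Webster curvature alone then bounds the spectrum. In section 2 we do the same for the operator that compares the boundary norm of a holomorphic $N$-form with its interior norm. The torsion is absorbed by a Hermitian form $\cP$ on $n$-forms, which contains the Paneitz form when $n=1$. We prove $\cP\geq0$ by means of a complete K\"ahler metric on $\Omega$, as Takeuchi \cite{T} did for $P_0$. The passage from forms on $M$ to $L^2$ harmonic forms is modelled on Rumin \cite{Ru} and Julg and Kasparov \cite{JK}.

Section 3 proves Theorem \ref{main4}. Section 4 deduces Theorems \ref{main1} and \ref{main3}, the latter along the lines of Ros' proof \cite{Ro} of Alexandrov's theorem. In section 5 we prove Theorem \ref{main2} by concentrating at a boundary point, as one does in the Yamabe problem \cite{JL1}.

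\section{The Bochner Formula and the Paneitz Form}
We need two regularity theorems for strictly pseudoconvex domains. The Bergman projection maps $(N,0)$-forms that are smooth on $\Ob$ into $\cA$ (Kohn, see \cite{CS}). In particular $\cA$ is dense in the space of $L^2$ holomorphic $N$-forms. The Szeg\H{o} projection, taken with respect to any smooth positive density, maps $C^\infty(M)$ to boundary values of holomorphic functions that are smooth on $\Ob$ (see \cite{BS}).

\begin{de}
An $n$-form $\omega$ on $M$ is \emph{admissible} if it is the pull-back of a smooth $(n,0)$-form $\tilde\omega$ on $\Ob$, and $\theta\wedge d\omega=0$. We let $\Pi\omega\in\cA$ be the Bergman projection of $\partial\tilde\omega$, and we put
\[
\cP(\omega)=\|\Pi\omega\|^2-i^{N^2}\int_M\omega\wedge d\bar\omega .
\]
\end{de}

By Stokes' theorem, $\Pi\omega$ is characterized by
\begin{equation}\label{Pi}
(\Pi\omega,\Psi)=(d\tilde\omega,\Psi)=i^{N^2}\int_M\omega\wedge\overline\Psi\qquad\text{for all }\Psi\in\cA .
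\end{equation}
So it does not depend on the extension $\tilde\omega$.

\begin{rem}
Let $n=1$ and $\varphi\in C^\infty(M)$. The form $\omega=\varphi_1\theta^1-i\varphi_{1\bar1}\theta$ is admissible, and $\Pi\omega=0$ because $\omega\wedge\overline\Psi=d\varphi\wedge\overline\Psi$. The coefficient of $\theta\wedge\theta^1$ in $d\omega$ is $i(\varphi_{\bar111}+iA_{11}\varphi_{\bar1})$. It follows that $\cP(\omega)=\int_M(P_0\varphi)\bar\varphi\,dV_\theta$, in the notation of \cite{CCY}.
\end{rem}

Fix a contact form $\theta$. Let $\Phi\in\cA$, write $\Phi=a\,\theta\wedge\sigma$ on $M$, and put
\[
\omega_\Phi=-i\,\iota_T\Phi=-ia\sigma .
\]
The covariant derivatives of $a$ are defined by $da-a\theta_\gamma{}^\gamma=a_\alpha\theta^\alpha+a_{\bar\alpha}\theta^{\bar\alpha}+a_0\theta$. Our Bochner formula is the following.

\begin{prop}\label{boch}
The form $\omega_\Phi$ is admissible, and
\begin{equation}\label{bf}
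\|\Pi\omega_\Phi\|^2=\frac1n\int_M\Big(\sum_\alpha|a_\alpha|^2+R|a|^2\Big)dV_\theta+\cP(\omega_\Phi).
\end{equation}
\end{prop}

\begin{proof}
If $X$ is a smooth $(1,0)$ vector field on $\Ob$ extending the $(1,0)$ part of $T$, then $\omega_\Phi$ is the pull-back of $-i\,\iota_X\Phi$. The structure equations give
\[
d\sigma=-\theta_\gamma{}^\gamma\wedge\sigma+\theta\wedge\tau,\qquad
\tau=\sum_\alpha\theta^1\wedge\dots\wedge\tau^\alpha\wedge\dots\wedge\theta^n,
\]
where $\tau^\alpha$ takes the place of $\theta^\alpha$. The form $\tau$ has type $(n-1,1)$ and vanishes exactly where $A$ does. Since $d\Phi=0$, we have $a_{\bar\alpha}=0$. Therefore
\begin{equation}\label{domega}
d\omega_\Phi=-iL_T\Phi=-i\,\theta\wedge(a_0\sigma+a\tau),
\end{equation}
and $\omega_\Phi$ is admissible.

For any function $b$, the identity $i^{N^2}=(-1)^n\,i\cdot i^{n^2}$ gives
\begin{equation}\label{pair}
i^{N^2}\omega_\Phi\wedge\overline{b\,\theta\wedge\sigma}=a\bar b\,dV_\theta .
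\end{equation}
Since $\sigma\wedge\bar\tau=0$, the torsion drops out when we combine (\ref{domega}) and (\ref{pair}):
\begin{equation}\label{hel}
i^{N^2}\int_M\omega_\Phi\wedge d\bar\omega_\Phi=\int_M a\,\overline{(-ia_0)}\,dV_\theta .
\end{equation}
The commutation relation for sections of the canonical bundle, together with $a_{\bar\beta}=0$, reads
\begin{equation}\label{comm}
a_{\alpha\bar\beta}=i\delta_{\alpha\beta}a_0+R_{\alpha\bar\beta}\,a .
\end{equation}
We take the trace, multiply by $\bar a$ and integrate by parts. The result is
\[
n\int_M(-ia_0)\bar a\,dV_\theta=\int_M\Big(\sum_\alpha|a_\alpha|^2+R|a|^2\Big)dV_\theta .
\]
The right side is real, so (\ref{bf}) follows from (\ref{hel}).
\end{proof}

\begin{prop}\label{pos}
For every admissible $\omega$ we have $\cP(\omega)\geq0$. If $\cP(\omega)=0$, then $d\omega=\Pi\omega$ on $M$.
\end{prop}

\begin{proof}
Put $\varphi=-\log(-\rho)$ and let $g$ be the metric with K\"ahler form
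\[
i\partial\bar\partial\varphi=\frac{i\partial\bar\partial\rho}{-\rho}+\frac{i\partial\rho\wedge\bar\partial\rho}{\rho^2}.
\]
It is complete, and $\bar\partial\varphi$ has bounded length. We use three standard facts.
\begin{enumerate}
\item[(i)] On a complete K\"ahler manifold, $L^2$ harmonic forms are closed. The orthogonal projection onto them preserves bidegrees, and contraction with the K\"ahler form preserves harmonicity. A closed $L^2$ form differs from its projection by an element of the $L^2$ closure of $dC_c^\infty$ (see \cite[Ch.~VIII]{D}).
\item[(ii)] If in addition the K\"ahler form has a bounded primitive, then $L^2$ harmonic forms of degree other than $N$ vanish (see \cite{DF,G}).
\item[(iii)] For a primitive $L^2$ form $h$ of type $(N-k,k)$ one has $(h,h)=(-1)^k\|h\|_g^2$.
\end{enumerate}

We first claim that a smooth $N$-form on $\Ob$ is in $L^2(g)$ if its pull-back to $M$ is a multiple of $\theta$. Near a boundary point, complete $e^0=\partial\rho$ to a smooth frame $e^0,\dots,e^n$ of $(1,0)$-forms. Then $g$ is comparable to $\rho^{-2}|e^0|^2+|\rho|^{-1}\sum|e^\alpha|^2$, and its volume density is comparable to $|\rho|^{-N-1}$. A monomial of degree $N$ with $k$ factors from $\{e^0,\bar e^0\}$ has squared length comparable to $|\rho|^{N+k}$. By hypothesis the coefficients of the monomials with $k=0$ are $O(\rho)$. This proves the claim.

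Thus $\eta=d\tilde\omega$ is a closed $L^2$ form, with components of types $(N,0)$ and $(n,1)$ only. Let $h=h'+h''$ be its harmonic projection, split according to these types. The pairing $(\ ,\ )$ is continuous on $L^2(g)$. So by (i) and Stokes' theorem,
\begin{equation}\label{orth}
(\eta-h,\beta)=0\qquad\text{for every smooth closed $L^2$ form $\beta$ of degree }N.
\end{equation}
The form $h'$ is closed, hence holomorphic. Taking $\beta\in\cA$ and using (\ref{Pi}), we find $h'=\Pi\omega$. The contraction of $h''$ with the K\"ahler form is harmonic of degree $N-2$, so $h''$ is primitive by (ii). Taking $\beta=\eta$ and $\beta=h$ in (\ref{orth}), we get from (iii)
\[
i^{N^2}\int_M\omega\wedge d\bar\omega=(\eta,\eta)=(h,h)=\|\Pi\omega\|^2-\|h''\|_g^2 .
\]
Hence $\cP(\omega)=\|h''\|_g^2\geq0$.

Suppose now that $h''=0$, and let $H=\ker\theta$. Let $\gamma_0$ be any $n$-form on $M$. Multiplication by $d\theta$ is an isomorphism from $\Lambda^{n-1}H^*$ to $\Lambda^{n+1}H^*$. So there is a form $\gamma=\gamma_0+\theta\wedge\gamma_1$ such that $d\gamma$ is a multiple of $\theta$. Extend $\gamma$ smoothly to $\Ob$. By the claim we may take $\beta=d\gamma$ in (\ref{orth}). Since $h=\Pi\omega$ is smooth on $\Ob$, and $d\omega-\Pi\omega$ is a multiple of $\theta$ on $M$, Stokes' theorem gives
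\[
\int_M(d\omega-\Pi\omega)\wedge\bar\gamma_0=0 .
\]
The wedge pairing on $\Lambda^nH^*$ is nondegenerate and $\gamma_0$ is arbitrary. Therefore $d\omega=\Pi\omega$ on $M$.
\end{proof}

\section{The Heintze--Karcher Inequality}
We begin with the rigidity statement needed for the case of equality. Its main step is the eigenvalue estimate for the Kohn Laplacian of \cite{CCY} (see \cite{LSW} for all $n$), applied to conjugates of CR functions. In Sasakian geometry this step is known as the Lichnerowicz obstruction \cite{GMSY}.

\begin{prop}\label{rig}
Suppose that $\theta$ has $A=0$ and constant $R>0$, and that $|\Psi|_\theta$ is a nonzero constant for some $\Psi\in\cA$. Then there is a biholomorphism $w:\Omega\to\B$ such that $\Psi$ is a constant multiple of $dw_1\wedge\dots\wedge dw_N$.
\end{prop}

\begin{proof}
Rescale $\theta$ so that $R=nN$, and write $\Psi=a\,\theta\wedge\sigma$. Since $|a|$ is constant and $a_{\bar\alpha}=0$, we have $a_\alpha=0$. Then (\ref{comm}) and (\ref{domega}) give
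\[
R_{\alpha\bar\beta}=N\delta_{\alpha\beta},\qquad L_T\Psi=iN\Psi\quad\text{on }M.
\]
The zero set of $\Psi$ is a compact analytic hypersurface of $\Omega$, so it is empty.

Since $A=0$, the functions $Tz_j$ are CR, and they extend holomorphically to $\Omega$. Thus $T=iZ-i\bar Z$ on $M$ for a holomorphic vector field $Z$ that is smooth on $\Ob$. We have $L_Z\Psi=N\Psi$, because both sides are holomorphic $N$-forms with the same pull-back to $M$. Also $Z\rho>0$ on $M$, because $\theta(T)=1$.

The flow $\psi_s$ of $\dot z=iZ(z)$ consists of automorphisms of $\Omega$. The flow $\phi_t$ of $\dot z=-Z(z)$ embeds $\Ob$ into $\Omega$ for $t>0$. By the Earle--Hamilton theorem \cite{EH}, $\phi_1$ has a unique fixed point $o$, and its iterates converge to $o$ uniformly. Each $\phi_t(o)$ is fixed by $\phi_1$, so $Z(o)=0$. Let $\Lambda$ be the linear part of $Z$ at $o$. The group $e^{is\Lambda}=d\psi_s(o)$ is bounded by Cauchy's estimates. After a linear change of coordinates, $\Lambda$ is therefore diagonal with real entries $\lambda_j$. Evaluating $L_Z\Psi=N\Psi$ at $o$ gives
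\begin{equation}\label{trace}
\lambda_1+\dots+\lambda_N=N .
\end{equation}

By Montel's theorem, the averages $\frac1S\int_0^Se^{-is\Lambda}(\psi_s-o)\,ds$ converge to a holomorphic map $w$ along some sequence $S\to\infty$. We have $dw(o)=I$ and $w\circ\psi_s=e^{is\Lambda}w$. Hence $Zw_j=\lambda_jw_j$ and $w=e^{t\Lambda}\,w\circ\phi_t$. Taking $t$ large, we see that $w$ extends to a smooth embedding of $\Ob$.

Let $f$ be the restriction of $w_j$ to $M$ and let $\lambda=\lambda_j$. Then $f_{\bar\alpha}=0$ and $f_0=i\lambda f$. The commutation relations of \cite{L} give $f_{\alpha\bar\beta}=-\lambda\delta_{\alpha\beta}f$ and
\[
f_{\alpha\beta\bar\beta}=f_{\alpha\bar\beta\beta}+inf_{\alpha0}+R_{\alpha\bar\gamma}f_\gamma=-N(\lambda-1)f_\alpha .
\]
Integrating by parts, we obtain
\[
\int_M\sum_{\alpha,\beta}|f_{\alpha\beta}|^2\,dV_\theta=N(\lambda-1)\int_M\sum_\alpha|f_\alpha|^2\,dV_\theta .
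\]
As $f$ is not constant, $\lambda\geq1$. By (\ref{trace}) all the $\lambda_j$ equal $1$, and then $(w_j)_{\alpha\beta}=0$.

Let $W$ be the $N\times N$ matrix on $M$ whose $j$th row is $(w_j,Z_1w_j,\dots,Z_nw_j)$. It is invertible, since $w_j=Zw_j$ and $Z,Z_1,\dots,Z_n$ span $T^{1,0}\C^N$ along $M$. The entries of $WW^*$ are $w_j\bar w_k+(w_j)_\alpha\overline{(w_k)_\alpha}$. They are annihilated by $Z_\beta$ and $Z_{\bar\beta}$, because $(w_j)_{\alpha\beta}=0$ and $(w_j)_{\alpha\bar\beta}=-\delta_{\alpha\beta}w_j$. So $WW^*$ is constant, and after a linear change of $w$ it is the identity. Then the first column of $W$ has length one, that is, $|w|=1$ on $M$. Hence $w(\Omega)=\B$.

Finally, write $\Psi=b\,dw_1\wedge\dots\wedge dw_N$. The equation $L_Z\Psi=N\Psi$ says that $\sum w_j\,\partial b/\partial w_j=0$, so $b$ is constant.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main4}}]
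Let $\langle\ ,\ \rangle$ be the inner product on $M$ that corresponds to $\int_M|\cdot|^2_\theta\,dV_\theta$. By (\ref{Pi}) and (\ref{pair}),
\begin{equation}\label{stek}
(\Pi\omega_\Phi,\Psi')=\langle\Phi,\Psi'\rangle\qquad\text{for all }\Phi,\Psi'\in\cA .
\end{equation}

We first find $\Phi\in\cA$ with $\Pi\omega_\Phi=\Psi$. Extend the coefficient of $\Psi$ to a compactly supported function and convolve it with $1/(\pi\bar z_1)$ in the first variable. This gives a smooth $(n,0)$-form $\xi$ with $\partial\xi=\Psi$ on $\Ob$. By Stokes' theorem there is $k\in C^\infty(M)$ with
\[
(\Psi,\Psi')=i^{N^2}\int_M\xi\wedge\overline{\Psi'}=\langle k\,dz,\Psi'\rangle\qquad\text{for all }\Psi'\in\cA .
\]
Let $S$ be the Szeg\H{o} projection for the density $|dz|_\theta^2\,dV_\theta$ and put $\Phi=(Sk)\,dz\in\cA$. Then $(\Psi,\Psi')=\langle\Phi,\Psi'\rangle$ for all $\Psi'\in\cA$. So $\Pi\omega_\Phi=\Psi$ by (\ref{stek}), and $\langle\Phi,\Psi\rangle=\|\Psi\|^2$.

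Write $\Phi=a\,\theta\wedge\sigma$ and $\Psi=b\,\theta\wedge\sigma$. Expanding the square and using (\ref{bf}), we obtain
\begin{equation}\label{deficit}
\begin{split}
n\int_M\frac{|b|^2}{R}\,dV_\theta-\|\Psi\|^2
&=\frac1n\int_M R\,\Big|a-\frac{nb}{R}\Big|^2dV_\theta\\
&\quad+\frac1n\int_M\sum_\alpha|a_\alpha|^2\,dV_\theta+\cP(\omega_\Phi).
\end{split}
\end{equation}
By Proposition \ref{pos} all three terms on the right are nonnegative. This proves (\ref{HK}).

Suppose that they all vanish and that $\Psi\neq0$. Then $a_\alpha=a_{\bar\alpha}=0$, so $|a|$ is a nonzero constant. Next, $R=nb/a$ is a real CR function, hence a constant, and so $|b|$ is constant too. By Proposition \ref{pos} we have $d\omega_\Phi=\Psi$ on $M$. Comparing with (\ref{domega}) gives $\tau=0$, that is, $A=0$. Now Proposition \ref{rig} applies.
\end{proof}

\begin{rem}
In particular $\langle\Psi,\Psi\rangle\geq\frac1n(\min R)\|\Psi\|^2$. This is the counterpart of the bound $\lambda\geq\min R$ of \cite{CCY}. On the standard sphere $R=nN$, $|dz|_\theta=1$ and $F(\B)=NV(\B)$, so equality holds for $\Psi=dz$.
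\end{rem}

\section{The Isoperimetric Inequality and the Critical Points}
We recall some facts from \cite{JL1}. Put $\Delta_bf=-(f_{\alpha\bar\alpha}+f_{\bar\alpha\alpha})$ and $L=(2+\frac2n)\Delta_b+R$. The contact form $\hat\theta=f^{2/n}\theta$ has curvature $\hat R=f^{-(n+2)/n}Lf$. Hence
\begin{equation}\label{sob}
Y(M)\,\|f\|^2_{L^{2N/n}}\leq\int_MfLf\,dV_\theta\qquad\text{for }f>0.
\end{equation}
If $Y(M)>0$, then some contact form has $R>0$, and $L$ is invertible on $C^\infty(M)$. By \cite{JL2}, the standard contact form realizes the Yamabe constant of the sphere. Thus
\begin{equation}\label{sphere}
Y(\partial\B)=nN\,F(\B)^{1/N}=n\,Q(\B).
\end{equation}

\begin{prop}\label{HB}
If $Y(M)>0$, then for all $\Psi\in\cA$,
\[
\|\Psi\|^2\leq\frac{n}{Y(M)}\Big(\int_M|\Psi|_\theta^{p}\,dV_\theta\Big)^{2/p}.
\]
If equality holds and $\Psi$ has no zero on $M$, then the conclusion of Proposition \ref{rig} holds.
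\end{prop}

\begin{proof}
Choose $\theta$ with $R>0$, and let $m$ be a smooth positive function with $m\geq|\Psi|_\theta$. Solve $Lf=m$. At a minimum point of $f$ we have $Rf\geq m$, so $f>0$. By (\ref{scale}), the form $\hat\theta=f^{2/n}\theta$ satisfies
\[
\hat R=f^{-(n+2)/n}m>0,\qquad |\Psi|_{\hat\theta}\leq\hat R,\qquad \hat R\,dV_{\hat\theta}=fm\,dV_\theta .
\]
The exponents $p$ and $2N/n$ are conjugate. So (\ref{sob}) and H\"older's inequality give $\int_Mfm\,dV_\theta\leq\|m\|_{L^p}^2/Y(M)$. Applying Theorem \ref{main4} to $\hat\theta$, we get
\[
\|\Psi\|^2\leq n\int_M\frac{|\Psi|^2_{\hat\theta}}{\hat R}\,dV_{\hat\theta}\leq n\int_Mfm\,dV_\theta\leq\frac{n}{Y(M)}\|m\|^2_{L^p}.
\]
Take $m=(|\Psi|^2_\theta+\ve)^{1/2}$ and let $\ve\to0$. If $\Psi$ has no zero on $M$, we may take $m=|\Psi|_\theta$. Equality then forces equality in (\ref{HK}) for $\hat\theta$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main1} and Corollary \ref{carl}}]
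If $Y(M)\leq0$, the inequality of the theorem is trivially strict. Otherwise apply Proposition \ref{HB} to $\Psi=dz$. Unimodular balls give equality by (\ref{sphere}). For the corollary, apply Proposition \ref{HB} to $\Psi=f(rz)\,dz$ on $\B$, use (\ref{sphere}), and let $r\to1$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main3}}]
Unimodular balls have constant curvature, because the sphere does. Conversely, let $\theta$ be the Fefferman contact form and suppose that $R$ is constant. Put $\Phi=dz=a\,\theta\wedge\sigma$. Since $|a|=1$ we have $a_\alpha=0$, and (\ref{comm}) gives $-ia_0=Ra/n$. By (\ref{domega}),
\[
d\omega_\Phi=\frac Rn\,\Phi-ia\,\theta\wedge\tau .
\]
Let $\xi$ be the contraction of $\Phi$ with $\frac1N\sum z_j\,\partial/\partial z_j$, so that $d\xi=\Phi$. On $M$ the form $\xi\wedge\theta$ is a multiple of $\theta\wedge\sigma$, hence $\xi\wedge\theta\wedge\bar\tau=0$. From (\ref{Pi}), (\ref{pair}) and Stokes' theorem we get the Minkowski formula
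\[
F(\Omega)=(d\xi,d\tilde\omega_\Phi)=i^{N^2}\int_M\xi\wedge d\bar\omega_\Phi=\frac Rn\,i^{N^2}\int_M\xi\wedge\overline\Phi=\frac Rn\,V(\Omega).
\]
Thus $R>0$, and equality holds in (\ref{HK}) for $\Psi=dz$. By Theorem \ref{main4}, $\Omega$ is a unimodular ball.
\end{proof}

\begin{exa}
The primitive $\xi$ is essential. Let $\Omega=\{\sum(\log|z_j|)^2<1\}$, the domain studied for $N=2$ in \cite{ESZ}, and let $\Psi=dz/(z_1\cdots z_N)$. In the coordinates $\log z_j$, real rotations and imaginary translations preserve $\Psi$ and act transitively on the boundary. So the contact form with $|\Psi|_\theta=1$ has constant curvature, although $\Omega$ is not even simply connected.
\end{exa}

\section{The Minimax Value}
In this section we write points of $\C^N$ as $(z,w)\in\C^n\times\C$, with $t=\im w$. We give $z$ weight one and $w$ weight two, and $O(k)$ stands for terms of weight at least $k$. We use two known results.

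By Diederich, Forn\ae ss and Wold \cite{DFW}, for each $q\in M$ there is a holomorphic embedding of a neighborhood of $\Ob$ that maps $\Ob$ into $\overline\B$ and $q$ to a point of $\partial\B$.

By Chern and Moser \cite{CM}, for a hypersurface $\re w=|z|^2+O(3)$ there is a polynomial map $(z+f,w+g)$, with $f=O(2)$ and $g=O(3)$, which takes it to
\begin{equation}\label{nf}
\re w=\psi(z,t)=|z|^2+\psi_4+\psi_5+\psi_6+O(7),
\end{equation}
where the polynomials $\psi_k$ have weight $k$ and are in normal form. The trace conditions of the normal form imply that each $\psi_k$ has mean zero on the spheres $|z|=\text{const}$, for fixed $t$. The term $\psi_4$ is a harmonic polynomial of bidegree $(2,2)$ in $z$. For $n\geq2$ it represents the Chern--Moser curvature, which vanishes identically only if $M$ is locally spherical.

We need these coordinates to be global.

\begin{prop}\label{coord}
Let $q\in M$. There is a holomorphic embedding $(z,w)$ of a neighborhood of $\Ob$, sending $q$ to $0$, such that $\Omega$ is given near $0$ by $\re w>\psi(z,t)$ with $\psi$ as in (\ref{nf}), and such that for some $c>0$,
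\begin{equation}\label{sector}
|w|\geq c|z|^2,\qquad |w+\ve|\geq c(|w|+\ve)\qquad\text{on }\Ob,\text{ for all }\ve>0 .
\end{equation}
\end{prop}

\begin{proof}
By \cite{DFW} and an affine change we may assume that $q=0$, that $\re w\geq c|z|^2$ on $\Ob$ with $0<c<1$, and that $M$ is given near $0$ by $\re w=|z|^2+\re P(z)+O(3)$. Here $P$ is a holomorphic quadratic form, and necessarily $|P|\leq(1-c)|z|^2$.

We first remove $P$. For small $\delta>0$ put
\[
\beta(w)=(1+w/\delta)^{-c/2},\qquad u=w-\beta(w)P(z).
\]
On the half plane $\re w\geq c|z|^2$ we have $|\beta|\leq1$, $|1-\beta|\leq1$ and $|\beta'P|\leq1/2$. The last bound shows that $(z,u)$ is an embedding. In these coordinates $M$ is given by $\re u=|z|^2+O(3)$.

Consider a point of $\Ob$ other than $0$. If $|\beta P|\leq|w|/2$, then $|u|\geq|w|/2$ and $|\arg u|\leq2\pi/3$. Otherwise $|z|^2>|w|/2$ and $|\beta|>c/2$. The latter forces $|w|=O(\delta)$, so for small $\delta$,
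\[
\re u\geq|z|^2+\re\big((1-\beta)P\big)-O(|w|^{3/2})\geq\frac c4\,|w| .
\]
In both cases $|u|$ is comparable to $|w|$ and $\arg u$ stays away from $\pm\pi$. Renaming $u$ as $w$, we have (\ref{sector}) with a smaller $c$.

Now let $(z+f,w+g)$ be the map of Chern and Moser. With a new small $\delta>0$, put
\[
K=(z+\chi f,\ w+\chi g),\qquad \chi=1-\Big(\frac{w}{w+\delta}\Big)^3 .
\]
Since $\chi=1+O(6)$, the map $K$ is locally invertible at $0$ and also produces (\ref{nf}). For $x=(z_0,w_0)\in\Ob\setminus\{0\}$ let $D_x$ be the polydisc about $x$ with radius $c'|w_0|^{1/2}$ in each $z_\alpha$ and radius $c'|w_0|$ in $w$, where $c'>0$ is small and fixed. On $D_x$, by (\ref{sector}),
\[
|f|\leq C|w_0|,\qquad |g|\leq C|w_0|^{3/2},\qquad |\chi|\leq\frac{C\delta}{\delta+|w_0|},
\]
with $C$ independent of $x$ and $\delta$. So when $D_x$ is rescaled to the unit polydisc, $K$ differs from the identity by $O(\delta^{1/2})$. For small $\delta$, Cauchy's estimates show that $K$ is an embedding on the concentric polydisc of half the size. If $y\in\Ob$ and $K(y)=K(x)$, the same bounds at $x$ and $y$ place $y$ in that polydisc, so $y=x$. They also show that (\ref{sector}) persists. Thus $K$ gives the required coordinates.
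\end{proof}

In these coordinates define the embeddings
\[
G_\ve(z,w)=\Big(\frac{\sqrt\ve\,z}{w+\ve},\ \frac{\ve}{w+\ve}\Big),\qquad\ve>0,
\]
and let $\kappa$ be the mean of $\psi_4^2$ on the sphere $|z|=1$.

\begin{prop}\label{exp}
We have $Q(G_\ve(\Omega))\to Q(\B)$ as $\ve\to0$. If $n\geq2$, then
\[
\frac{Q(G_\ve(\Omega))}{Q(\B)}=1-\frac{(n+2)(n+3)}{2(n-1)}\,\kappa\,\ve^2+O(\ve^{5/2}).
\]
\end{prop}

\begin{proof}
On a graph $\re w=\psi(z,t)$, Fefferman's measure is a constant multiple of $J(\psi)^{1/(N+1)}dx$ (see \cite{F}). Here $dx$ is Lebesgue measure in $(z,t)$, and $J(\psi)$ is minus the bordered complex Hessian determinant of $\psi-\re w$. If $\psi$ does not depend on $t$, then $J(\psi)=\frac14\det(\partial^2\psi/\partial z_\alpha\partial\bar z_\beta)$.

Put $\psi^\ve(z,t)=\ve^{-1}\psi(\sqrt\ve z,\ve t)$, so that $J(\psi^\ve)(z,t)=J(\psi)(\sqrt\ve z,\ve t)$. Put also $\nu=1+|z|^2+|t|$. The Jacobian of $G_\ve$ has modulus $\ve^{(N+1)/2}|w+\ve|^{-N-1}$. By (\ref{sector}), the complement of a fixed neighborhood of $q$ contributes $O(\ve^N)$ to both area and volume. So for a small fixed $r>0$, and with constants $c_1,c_2$ depending only on $N$,
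\begin{equation}\label{FV}
\begin{split}
F(G_\ve(\Omega))&=c_1\int_{\ve\nu\leq r}J(\psi^\ve)^{1/(N+1)}\,|1+\psi^\ve+it|^{-2N}dx+O(\ve^N),\\
V(G_\ve(\Omega))&=c_2\int_{\ve\nu\leq r}\int_{\psi^\ve}^\infty|1+s+it|^{-2N-2}\,ds\,dx+O(\ve^N).
\end{split}
\end{equation}
Both integrands in $x$ are $O(\nu^{-2N})$, and $\nu^{-b}$ is integrable when $b>N$. By dominated convergence, the limits are the area and volume of the image of $\{\re w>|z|^2\}$ under $G_1$. This image is the ball $\{|z|^2+|w|^2<\re w\}$, which proves the first assertion.

Let $n\geq2$. On the region of integration,
\[
\psi^\ve=|z|^2+\ve\psi_4+\ve^{3/2}\psi_5+\ve^2\psi_6+O\big(\nu(\ve\nu)^{5/2}\big).
\]
By Taylor's theorem each integrand has an expansion in powers $\ve^{k/2}$, $0\leq k\leq4$, with coefficients $O(\nu^{k/2-2N})$ and remainder $O(\ve^{5/2}\nu^{5/2-2N})$. Since $N\geq3$, all these bounds are integrable, and integrating the coefficients over the whole space introduces an error $O(\ve^N)$. The terms linear in $\psi_4$, $\psi_5$ or $\psi_6$ integrate to zero, because they are $U(n)$-invariant linear functionals of polynomials with zero spherical means.

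Only the term quadratic in $\psi_4$ remains. To compute it we may replace $\psi^\ve$ by $\phi=|z|^2+\ve\psi_4$, and integrate first in $s$ and $t$. Up to constant factors, the two integrands become
\[
\det(I+\ve E)^{1/(n+2)}(1+\phi)^{-2n-1}\qquad\text{and}\qquad(1+\phi)^{-2n-2},
\]
where $E$ is the complex Hessian of $\psi_4$. As $E$ is trace free,
\[
\det(I+\ve E)^{1/(n+2)}=1-\frac{\ve^2|E|^2}{2(n+2)}+\cdots .
\]
For a harmonic polynomial $h$ of bidegree $(j,k)$ on $\C^n$, the mean of $\sum|\partial h/\partial z_\alpha|^2$ on the unit sphere is $j(n+j+k-1)$ times that of $|h|^2$. Using this and its conjugate, we find that $|E|^2$ has mean $4(n+2)(n+3)\kappa$. Put
\[
I(j,k)=\int_0^\infty\frac{y^{j-1}\,dy}{(1+y)^k}=\frac{\Gamma(j)\Gamma(k-j)}{\Gamma(k)} .
\]
In polar coordinates with $y=|z|^2$, the coefficient of $\ve^2$ in $\log F$ is
\begin{multline*}
\kappa\,\frac{-2(n+3)I(n+2,2n+1)+(2n+1)(n+1)I(n+4,2n+3)}{I(n,2n+1)}\\
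=\kappa\,\frac{(n+1)(n+3)(n-2)}{2(n-1)},
\end{multline*}
and the coefficient of $\ve^2$ in $\log V$ is
\[
\kappa\,\frac{(n+1)(2n+3)I(n+4,2n+4)}{I(n,2n+2)}=\kappa\,\frac{(n+2)(n+3)}{2}.
\]
Since $\log Q=\frac{n+2}{n+1}\log F-\log V$, the expansion follows.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main2}}]
An embedding $G$ of $\overline\B$ as in the definition of $Q_*$ restricts to a CR equivalence of the boundaries. So Theorem \ref{main1} and (\ref{sphere}) give $Q(G(\B))\geq Q(\B)$, that is, $Q_*(\B)=Q(\B)$. By Proposition \ref{exp}, $Q_*(\Omega)\leq Q(\B)$ for every $\Omega$.

Suppose that $N\geq3$ and that $M$ is not locally spherical. Choose $q$ where the Chern--Moser curvature is nonzero. Then $\kappa>0$, and Proposition \ref{exp} gives $Q_*(\Omega)<Q(\B)$. Finally, if $M$ is locally spherical and simply connected, its developing map is a covering of $\partial\B$, hence a CR diffeomorphism. This map and its inverse extend holomorphically, so $\Omega$ is biholomorphic to $\B$.
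\end{proof}

\begin{thebibliography}{GMSY}

\bibitem[BH]{BH} D. Barrett and C. Hammond, \emph{Remarks on variational problems for Fefferman's measure}, preprint, 2011.

\bibitem[BS]{BS} L. Boutet de Monvel and J. Sj\"ostrand, \emph{Sur la singularit\'e des noyaux de Bergman et de Szeg\H{o}}, Ast\'erisque 34--35 (1976), 123--164.

\bibitem[Bu]{Bu} J. Burbea, \emph{Sharp inequalities for holomorphic functions}, Illinois J. Math. 31 (1987), 248--264.

\bibitem[Ca]{Ca} T. Carleman, \emph{Zur Theorie der Minimalfl\"achen}, Math. Z. 9 (1921), 154--160.

\bibitem[CCY]{CCY} S. Chanillo, H.-L. Chiu and P. Yang, \emph{Embeddability for 3-dimensional Cauchy--Riemann manifolds and CR Yamabe invariants}, Duke Math. J. 161 (2012), 2909--2921.

\bibitem[CS]{CS} S.-C. Chen and M.-C. Shaw, \emph{Partial Differential Equations in Several Complex Variables}, AMS/International Press, 2001.

\bibitem[CM]{CM} S. S. Chern and J. K. Moser, \emph{Real hypersurfaces in complex manifolds}, Acta Math. 133 (1974), 219--271.

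\bibitem[D]{D} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, Institut Fourier, 2012.

\bibitem[DFW]{DFW} K. Diederich, J. E. Forn\ae ss and E. F. Wold, \emph{Exposing points on the boundary of a strictly pseudoconvex or a locally convexifiable domain of finite 1-type}, J. Geom. Anal. 24 (2014), 2124--2134.

\bibitem[DL]{DL} S. Donaldson and F. Lehmann, \emph{Volume functionals on pseudoconvex hypersurfaces}, preprint, 2023.

\bibitem[DF]{DF} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. 118 (1983), 593--618.

\bibitem[EH]{EH} C. J. Earle and R. S. Hamilton, \emph{A fixed point theorem for holomorphic mappings}, Proc. Sympos. Pure Math. 16 (1970), 61--65.

\bibitem[ESZ]{ESZ} P. Ebenfelt, D. N. Son and D. Zaitsev, \emph{A family of compact strictly pseudoconvex hypersurfaces in $\C^2$ without umbilical points}, arXiv:1609.02415.

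\bibitem[F]{F} C. Fefferman, \emph{Parabolic invariant theory in complex analysis}, Adv. Math. 31 (1979), 131--262.

\bibitem[GMSY]{GMSY} J. Gauntlett, D. Martelli, J. Sparks and S.-T. Yau, \emph{Obstructions to the existence of Sasaki--Einstein metrics}, Comm. Math. Phys. 273 (2007), 803--827.

\bibitem[G]{G} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991), 263--292.

\bibitem[H]{H} C. Hammond, \emph{Variational problems for Fefferman hypersurface measure and volume-preserving CR invariants}, J. Geom. Anal. 21 (2011), 372--408.

\bibitem[JL1]{JL1} D. Jerison and J. M. Lee, \emph{The Yamabe problem on CR manifolds}, J. Differential Geom. 25 (1987), 167--197.

\bibitem[JL2]{JL2} D. Jerison and J. M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. 1 (1988), 1--13.

\bibitem[JK]{JK} P. Julg and G. Kasparov, \emph{Operator $K$-theory for the group $SU(n,1)$}, J. Reine Angew. Math. 463 (1995), 99--152.

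\bibitem[Ku]{Ku} A. Kulikov, \emph{Functionals with extrema at reproducing kernels}, Geom. Funct. Anal. 32 (2022), 938--949.

\bibitem[L]{L} J. M. Lee, \emph{Pseudo-Einstein structures on CR manifolds}, Amer. J. Math. 110 (1988), 157--178.

\bibitem[Li]{Li} S.-Y. Li, \emph{Characterization for a class of pseudoconvex domains whose boundaries having positive constant pseudo scalar curvature}, Comm. Anal. Geom. 17 (2009).

\bibitem[LSW]{LSW} S.-Y. Li, D. N. Son and X. Wang, \emph{A new characterization of the CR sphere and the sharp eigenvalue estimate for the Kohn Laplacian}, Adv. Math. 281 (2015), 1285--1305.

\bibitem[LS]{LS} X. Li and G. Su, \emph{Contraction property on complex hyperbolic ball}, preprint, 2024.

\bibitem[Ro]{Ro} A. Ros, \emph{Compact hypersurfaces with constant higher order mean curvatures}, Rev. Mat. Iberoamericana 3 (1987), 447--453.

\bibitem[Ru]{Ru} M. Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. 39 (1994), 281--330.

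\bibitem[T]{T} Y. Takeuchi, \emph{Nonnegativity of the CR Paneitz operator for embeddable CR manifolds}, Duke Math. J. 169 (2020), 3417--3438.

\end{thebibliography}

\end{document}
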